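# The realization problem for riemannian foliations on compact manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A riemannian foliation on a closed manifold has a structural Lie algebra (cf. [Mo]), and its holonomy pseudogroup is compactly generated (cf. [H2]). The realization problem asks whether every Lie algebra, and every compactly generated pseudogroup of isometries, is obtained in this way.

We show that both answers are negative. The algebra defined by $[e_0,e_1]=e_1$, $[e_0,e_2]=\sqrt2\,e_2$, $[e_1,e_2]=0$ is not a structural algebra. The maps $z+1$, $2z$, $3z$ generate a compactly generated pseudogroup of isometries of the hyperbolic plane which no foliation of a closed manifold realizes. We also obtain new realizable groups by cutting and doubling non-compact foliated manifolds.

&nbsp;

Since the work of E. Fedida [Fe] and P. Molino [Mo], the study of riemannian foliations on closed manifolds rests on that of Lie foliations. The transverse structure of a Lie foliation is given by a simply connected Lie group $G$ and a subgroup $\Gamma$, the holonomy group. A. Haefliger raised the problem of deciding which transverse structures occur on closed manifolds (cf. [H1, H2, H3]; see also É. Ghys's list of problems [Gh]). He found a necessary condition, compact generation. This leaves two basic questions. Does every $G$ occur? Is compact generation sufficient?

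Haefliger answered both positively for nilpotent groups. For solvable $G$, G. Meigniez realized every finitely generated $\Gamma$ containing a cocompact polycyclic subgroup, and he studied the arithmetic meaning of compact generation (cf. [M1, M2]). He later found a compactly generated pseudogroup which is not realizable (cf. [M3]), but his example is not riemannian.

Further restrictions are known under additional hypotheses. Those of [GR, HLR] prescribe the dimension of the leaves or of their closures. H. Nozawa's theorem that the periods of the tautness class are logarithms of algebraic integers assumes a polycyclic fundamental group or leaves of polynomial growth (cf. [No]). As far as we know, the two questions have remained open in general.

In this work we answer both. Write $GA$ for the group of increasing affine maps of $\mathbb R$, and $\Gamma(x,y)$ for the subgroup generated by $z+1$, $xz$ and $yz$. We prove:

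- The holonomy group of a solvable Lie foliation on a closed manifold contains a basis of $G/[G,G]$ whose adjoint eigenvalues have algebraic moduli (Theorem 2.2.2). Consequently, uncountably many Lie algebras of dimension three are not structural algebras (Theorem 2.2.3).
- The pseudogroup defined by $\Gamma(2,3)$ is compactly generated but not realizable (Theorem 2.3.1).
- For solvable $G$, realizability is a homotopy lifting property (Theorem 2.1.2). It holds for $\Gamma(2,3-\sqrt6)$, which has no cocompact polycyclic subgroup.

The doubling used for Theorem 2.1.2 has a precedent in the work [RSW] of J. I. Royo Prieto, M. Saralegi-Aranguren and R. Wolak. They study a non-compact foliated manifold through Molino's desingularisation, which closes it up by gluing copies of it along collars defined by radius maps. They detect its tautness by twisted cohomology. Here we close up a non-compact realization of $\Gamma$ in the same manner, with the difference that the leaves cross the collar.

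The obstructions come from the homology twisted by characters of the translation subgroup of $\Gamma$. This homology vanishes for generic characters, but not for all of them. The exceptional characters determine finite dimensional rational subspaces. The manifold fibers over the circle, and a power of the monodromy must preserve one of these subspaces.

Throughout, manifolds are smooth and connected, $M$ is a closed manifold of dimension $m$, and $G$ is a simply connected Lie group with Lie algebra $\mathfrak g$.

## 1. Lie foliations

We recall the objects involved in the problem (see [Mo, H2] for details) and introduce the twisted homology.

**1.1. Holonomy groups.** A *Lie $\mathfrak g$-foliation* on a manifold $P$ is the kernel of a $\mathfrak g$-valued 1-form $\omega$ which is onto at each point and satisfies $d\omega+\frac12[\omega,\omega]=0$. Equivalently, it is given by a subgroup $\Gamma\subset G$, a connected regular $\Gamma$-covering $\widehat P\to P$, and an equivariant submersion $D\colon\widehat P\to G$, with $D^*(g^{-1}dg)=\omega$. The group $\Gamma$ is the *holonomy group*. We call it *realizable* when $P$ can be taken closed.

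On a closed manifold $M$ we fix vector fields $X_\xi$, linear in $\xi\in\mathfrak g$, with $\omega(X_\xi)=\xi$. Their lifts to $\widehat M$ are complete, and their flows cover the right translations by $\exp t\xi$. The map $D$ is then a fibration with connected fibers (cf. [Fe]).

Let $\ell\colon G\to\mathbb R$ be a non-zero Lie group morphism. The form $\ell_*\omega$ is closed and has no zeros. Tischler's argument [Ti] gives:

(T) Every morphism $\chi\colon\Gamma\to\mathbb Q$ close enough to $\ell|_\Gamma$ is non-zero, and $\widehat M/\ker\chi\cong F\times\mathbb R$ for a closed manifold $F$.

**1.2. The structural algebra.** Lift a riemannian foliation of $M$ to its bundle of transverse orthonormal frames. By Molino's theorem, the closure of a lifted leaf is a closed manifold on which the foliation is a Lie $\mathfrak g$-foliation. This $\mathfrak g$ is the *structural algebra*.

For a singular riemannian foliation of $M$, the regular stratum embeds as a saturated open subset of its desingularisation, which is a regular riemannian foliation of a closed manifold (cf. [RSW, 1.7]). The structural algebra of the singular foliation is that of this regular one. In both cases, therefore, $G$ has a realizable subgroup.

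**1.3. Compact generation.** A dense subgroup $\Gamma\subset G$, acting on the left, generates a pseudogroup of isometries of any left invariant metric. This pseudogroup is *compactly generated* if there are a non-empty relatively compact open set $U\subset G$ and a finite set $S\subset\Gamma$ with the following property. Whenever $u$ and $\gamma u$ lie in $U$, with $\gamma\in\Gamma$, we can write $\gamma=s_l\cdots s_1$ with $s_i\in S$ and all the points $s_i\cdots s_1u$ in $U$.

It is enough to keep these intermediate points in a fixed compact set. Indeed, finitely many elements of $\Gamma$ bring every point of that set back to $U$, and we can enlarge $S$ accordingly.

Suppose that a foliation of $M$ has holonomy pseudogroup equivalent to this one. It is then a Lie foliation with holonomy group $\Gamma'\subset\Gamma$. Its leaves correspond both to the $\Gamma$-orbits and, by 1.1, to the $\Gamma'$-orbits. So $\Gamma'=\Gamma$, and $\Gamma$ is realizable.

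We write $(b,a)\in GA$ for the map $z\mapsto az+b$. With a suitable left invariant metric, $GA$ is the hyperbolic plane. We have
$$\Gamma(x,y)=\mathbb Z[x^{\pm1},y^{\pm1}]\rtimes\langle x,y\rangle .$$
The next lemma is an elementary case of the questions studied in [M2].

**Lemma 1.3.1.** *The dense subgroup $\Gamma(2,3)\subset GA$ defines a compactly generated pseudogroup.*

*Proof.* It suffices to write the elements of $\Gamma(2,3)$ lying in a given compact set as words in the three generators with uniformly bounded partial products. We use the following fact: real numbers bounded by $b$, whose sum is bounded by $c$, can be ordered so that all the partial sums are bounded by $b+c$.

Applied to logarithms, this settles the case of dilations. Conjugating the unit translation by dilations, we get uniformly bounded words for the translations by $\pm q$, with $q\in\langle2,3\rangle\cap[1,3]$.

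These numbers $q$ include $1$ and fractions $3^j/2^i$ and $2^i/3^j$ with arbitrarily large denominators. So they generate $\mathbb Z[1/6]$ additively, and the same fact settles the case of translations. Finally, $(b,a)=(b,1)(0,a)$. ∎

**1.4. Twisted homology.** Let $\widehat M\to M$ be a connected regular covering with group $\Gamma$, and let $A\subset\Gamma$ be a torsion-free abelian normal subgroup. Put $\Lambda=\mathbb Q[A]$. Triangulate $M$ and let $C$ be the rational simplicial chain complex of $\widehat M$. It is a complex of free $\Lambda$-modules in degrees $0,\dots,m$.

The *support* is the set of prime ideals $\mathfrak p\subset\Lambda$ with $H_*(C)_{\mathfrak p}\neq0$. It is invariant under conjugation by $\Gamma$. We write $k(\mathfrak p)$ for the fraction field of $\Lambda/\mathfrak p$. The complex $C\otimes_\Lambda k(\mathfrak p)$ computes the homology of $\widehat M/A$ twisted by $A\to k(\mathfrak p)^*$.

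The ring $\Lambda$ need not be noetherian. Exhaust $A$ by finitely generated subgroups $A_1\subset A_2\subset\cdots$ and put $\Lambda_i=\mathbb Q[A_i]$. For an ideal $J$ we define
$$\operatorname{ht}J=\sup_i\ \operatorname{ht}(J\cap\Lambda_i),$$
the unit ideal having infinite height. Since $\Lambda_{i+1}$ is free over $\Lambda_i$, the sequence is non-decreasing by going-down. Its supremum does not depend on the exhaustion, so it is $\Gamma$-invariant. We put
$$h=\min\{\operatorname{ht}\operatorname{Ann}(z)\mid 0\ne z\in H_*(C)\},$$
and we denote by $\mathcal P$ the set of primes of height $h$ in the support.

A morphism $\theta\colon A\to\mathbb R$ defines a grading of $\Lambda$. Let $J\subset\Lambda$ be a vector subspace. It is spanned by its *circuits*, the non-zero elements involving a minimal set of elements of $A$. Let $E(J)\subset A\otimes\mathbb Q$ be spanned by the differences $a-a'$ of elements occurring in a common circuit. Since $J$ is graded exactly when all its circuits are homogeneous, we have
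$$J\text{ is }\theta\text{-graded}\iff\theta\text{ vanishes on }E(J).\tag{1}$$
Also, $E(\gamma J)=\gamma E(J)$ for $\gamma\in\Gamma$.

**Proposition 1.4.1.**

(a) *We have $h\le m$ and $\mathcal P\neq\emptyset$.*

(b) *If $\mathfrak p\in\mathcal P$, then $E(\mathfrak p)$ is finite dimensional and $C\otimes_\Lambda k(\mathfrak p)$ is not acyclic.*

(c) *Let $N$ be a subgroup with $A\subset N\subset\Gamma$ such that $\widehat M/N$ has the homotopy type of a finite complex. Then there is a finitely generated ideal $I$, with $\operatorname{ht}I\ge h$, such that every prime of the support contains an $N$-conjugate of $I$. Moreover, the subspaces $E(\mathfrak p)$, $\mathfrak p\in\mathcal P$, form finitely many $N$-orbits.*

The proof is given in the Appendix.

## 2. Realization

Every finitely generated $\Gamma\subset G$ is the holonomy group of a Lie foliation on some manifold. Take a manifold $W$ with a connected regular $\Gamma$-covering $\widehat W$, and put $P=(G\times\widehat W)/\Gamma$. We first determine when such a foliation can be closed up. We then give two obstructions.

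**2.1. Characterization: cutting and doubling.** The first step of the next proof adapts the Smale–Williams solenoid and M. Mather's mapping torus trick [Ma]. The other two parallel the radius maps and the gluing of [RSW, 1.4, 1.6].

**Lemma 2.1.1.** *Let $P$ carry a Lie foliation with finitely generated holonomy group $\Gamma$. Suppose there is a smooth homotopy $\Theta_t\colon P\to P$ along the leaves, with $\Theta_0=\mathrm{Id}$ and $\Theta_1(P)$ relatively compact. Then $\Gamma$ is realizable.*

*Proof.* *(i) A trapping region.* Choose a compact connected domain $K\subset P$ whose interior contains the closure of $\Theta_1(P)$, and such that $\pi_1(K)\to\Gamma$ is onto. Choose an embedding $j\colon P\to\mathbb R^a$ and a closed ball $B$ containing $j(K)$ in its interior. Pull the form $\omega$ back to $P\times\mathbb R^a$.

The map $(t,p)\mapsto(t,\Theta_t(p),j(p))$ embeds $[0,1]\times K$ in $[0,1]\times P\times\mathbb R^a$. So the velocity $(\partial_t\Theta_t,0)$ extends to a compactly supported, time-dependent vector field tangent to the leaves. Its time-one map $\Psi$ satisfies $\Psi(p,j(p))=(\Theta_1(p),j(p))$ for $p\in K$. For small $\varepsilon>0$, the diffeomorphism
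$$f(p,u)=\Psi(p,j(p)+\varepsilon u)$$
therefore sends $\Omega=K\times B$ into its interior.

The map $f$ is isotopic to the identity along the leaves. Hence it has a $\Gamma$-equivariant lift preserving $D$. Its mapping torus $P_f$, defined by $(v,t+1)\sim(f(v),t)$, inherits a Lie foliation with holonomy group $\Gamma$, and $\partial_t$ is tangent to the leaves.

*(ii) A radius map.* Let $\beta\colon P\times\mathbb R^a\to[0,1]$ be smooth, supported in $\Omega$ and equal to $1$ on $f(\Omega)$. Let $s\colon\mathbb R\to[0,1]$ be smooth, with $s=0$ on $(-\infty,0]$, $s=1$ on $[2,\infty)$ and $s'>0$ on $(0,2)$. The formula
$$\rho(v,t)=\sum_{n\in\mathbb Z}\big(s(t-n+1)-s(t-n)\big)\,\beta(f^n v)$$
defines a smooth function with compact support on $P_f$.

If $\beta(f^nv)>0$, then $\beta(f^{n+1}v)=1$. So, along an orbit of $\partial_t$, either $\rho$ is identically $0$ or $1$, or
$$\rho=b\,s(t-n_0+1)+(1-b)\,s(t-n_0)$$
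for some $n_0\in\mathbb Z$ and $b\in[0,1]$. It follows that $\partial_t\rho>0$ wherever $0<\rho<1$.

Let $M_0$ be the component of $\{\rho\geq1/2\}$ containing $f^2(\Omega)\times\{0\}$. It is a compact manifold whose boundary is transverse to $\partial_t$. By the choice of $K$, its holonomy group is $\Gamma$.

*(iii) The double.* We have $\omega(\partial_t)=0$ and $L_{\partial_t}\omega=0$. So, in the collar of $\partial M_0$ given by the flow, $\omega$ is pulled back from $\partial M_0$. It therefore defines a Lie foliation on the double of $M_0$. The holonomy morphism factors through the folding map onto $M_0$, so its image is $\Gamma$. ∎

This reduces the problem to homotopy theory.

**Theorem 2.1.2.** *Let $G$ be contractible, for instance solvable. For a subgroup $\Gamma\subset G$, the following are equivalent.*

(a) *$\Gamma$ is realizable.*

(b) *There are a compact space $Y$ with the homotopy type of a finite complex, a path-connected regular $\Gamma$-covering $\widehat Y$, an equivariant continuous map $D\colon\widehat Y\to G$, and an equivariant homotopy $L_t\colon G\times\widehat Y\to\widehat Y$ with*
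$$L_0(g,p)=p,\qquad D(L_1(g,p))=g.$$

*Proof.* (a) ⇒ (b). Take $Y=M$. Choose paths $c_t(g)$ from the identity to $g$, depending smoothly on $g$. Let $L_t(g,p)$ be the lift of the path $D(p)\,c_t(D(p)^{-1}g)$ which starts at $p$ and is tangent to the fields $X_\xi$.

(b) ⇒ (a). Let $W$ be an open subset of a euclidean space, homotopy equivalent to $Y$. We get mutually inverse equivariant homotopy equivalences $i\colon\widehat Y\to\widehat W$ and $r\colon\widehat W\to\widehat Y$.

Deform $(g,w)$ first to $(g,ir(w))$ and then through $(g,iL_t(g,r(w)))$. This induces a homotopy of $P=(G\times\widehat W)/\Gamma$ along the leaves. It ends in the image of the compact space $Y$ under $p\mapsto(D(p),i(p))$.

Approximate the corresponding homotopy $P\times[0,1]\to W$ by a smooth one, relative to $t=0$, and lift it along the leaves. Lemma 2.1.1 applies. ∎

**Corollary 2.1.3.** *If $x>1>y>0$ are algebraic integers, then $\Gamma(x,y)$ is realizable.*

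*Proof.* Put $\Gamma=\Gamma(x,y)$, $\mathcal O=\mathbb Z[x,y]$ and $\mathcal O_{\mathbb R}=\mathcal O\otimes\mathbb R$. Let $\iota\colon\mathcal O_{\mathbb R}\to\mathbb R$ extend the inclusion of $\mathcal O$, and let $e_*$ be the idempotent of the corresponding real factor. Multiplication by $x$ and $y$ gives commuting maps of the torus $\mathcal O_{\mathbb R}/\mathcal O$. Let $Y$ be their iterated mapping torus.

The group $\pi_1(Y)$ maps onto $\Gamma$. The associated covering $\widehat Y$ is the quotient of $\Gamma\times\mathcal O_{\mathbb R}\times[0,\infty)^2$ by the relations
$$\begin{aligned}(\gamma(b,1),e,s,t)&\sim(\gamma,e+b,s,t)\qquad(b\in\mathcal O),\\(\gamma(0,x),e,s+1,t)&\sim(\gamma,xe,s,t),\\(\gamma(0,y),e,s,t+1)&\sim(\gamma,ye,s,t).\end{aligned}$$
The map $D(\gamma,e,s,t)=\gamma\cdot(\iota(e),x^{-s}y^{-t})$ is well defined and equivariant. So are the three motions
$$e\mapsto e+ux^{-s}y^{-t}e_*\ \ (u\in\mathbb R),\qquad s\mapsto s+u\ \ (u\ge0),\qquad t\mapsto t+u\ \ (u\ge0).$$
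They cover the right translations by $(u,1)$, $(0,x^{-u})$ and $(0,y^{-u})$.

Given $(g,p)$, write $D(p)^{-1}g=(b,1)(0,a)$. Apply the first motion for time $b$. Then apply the second for time $-\log a/\log x$ if $a\le1$, or the third for time $-\log a/\log y$ if $a\geq1$. This defines the required homotopy $L_t$. ∎

**2.1.4. Remark.** The number $2^i(3-\sqrt6)^j$ has norm $4^i3^j$, so it is a unit only for $i=j=0$. A cocompact polycyclic subgroup of $GA$ has a non-zero, finitely generated group of translations, so its ratios are units, and they are not all equal to $1$. Hence $\Gamma(2,3-\sqrt6)$ has no such subgroup, and Meigniez's sufficient condition is not necessary.

**2.2. First obstruction: algebraic eigenvalues.** Consider a Lie foliation on $M$, and suppose for the moment that $V=[G,G]$ is abelian. Then $V$ and $G/V$ are vector groups. We apply 1.4 with $A=\Gamma\cap V$. The quotient $Q=\Gamma/A\subset G/V$ is free abelian, say of rank $n$.

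Let $\alpha\colon G/V\to\mathbb C$ be a weight of $V$ with $\operatorname{Re}\alpha\neq0$. There is a non-zero $\mathbb R$-linear map $\zeta\colon V\to\mathbb C$ with
$$\zeta(gvg^{-1})=e^{\alpha(g)}\zeta(v).$$
We normalize it so that $\zeta(w_0)=-1$ for some $w_0\in V$, and we put $\theta=\operatorname{Re}\zeta$.

The next lemma plays the exponential distortion of $V$ against the polynomial growth of $Q$.

**Lemma 2.2.1.** *If $\mathfrak p\subset\Lambda$ is a $\theta$-graded prime, then $C\otimes_\Lambda k(\mathfrak p)$ is acyclic.*

*Proof.* Lift a riemannian metric of $M$ to $\widehat M$. Let $\tau\colon\widehat M\to G/V$ be induced by $D$. A *slab* is the preimage under $\tau$ of a compact set.

Choose a smooth section $s$ of $G\to G/V$ and extend $\theta$ to $G$ by $\theta(v\,s(t))=\theta(v)$. For $p\in\widehat M$ write $\theta(p)=\theta(D(p))$, and for a simplex $\sigma$ let $\theta(\sigma)$ be the value at its barycenter. Then $\theta(ap)=\theta(a)+\theta(p)$ for $a\in A$.

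The difference $\theta(gg')-\theta(g)$ depends only on $g'$ and on the class of $g$ in $G/V$. Since $M$ is compact, the oscillation of $\theta$ is therefore uniformly bounded on the simplices meeting a given slab.

Let $z$ be a cycle of degree $j$ in $C\otimes_\Lambda k(\mathfrak p)$. After multiplying it by a non-zero scalar, we may suppose that it is the image of a chain $\hat z\in C_j$. Fix a slab containing $\hat z$. Below, $c$ denotes constants independent of the parameter $r$.

*(i) A long translation with a short track.* Choose $\xi\in\mathfrak g$ with $\operatorname{Re}\alpha(\xi)=1$, and let $T^t$ be the flow of $X_\xi$. We let $r\ge1$ tend to infinity through values with $e^{r\alpha(\xi)}=e^r$. Put $w_r=\operatorname{Ad}(\exp r\xi)w_0$, so that $\theta(w_r)=-e^r$. Define on $\widehat M$ the vector field
$$Z_r(p)=X_{\operatorname{Ad}(D(p))^{-1}w_r}(p).$$
It is $A$-invariant, it preserves $\tau$, and it is bounded on each slab. So it is complete, and its flow $Z_r^u$ covers the left translation by $uw_r$.

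The group $G$ acts on $V$ through an abelian quotient. Hence $Z_r$ coincides at $T^r(p)$ with $X_{\operatorname{Ad}(D(p))^{-1}w_0}$, which is bounded independently of $r$ when $p$ is in our slab. Consider the $A$-equivariant homotopy
$$\Phi^u=T^{-r}\circ Z_r^u\circ T^r,\qquad 0\le u\le1.$$
For $p$ in the slab it satisfies
$$\tau(\Phi^up)=\tau(p),\qquad \operatorname{dist}(p,\Phi^up)\le cr,\qquad\theta(\Phi^1p)=\theta(p)-e^r.$$

Apply equivariant cellular approximation, keeping the image of each closed cell in the smallest subcomplex containing it. We obtain $\Lambda$-linear maps $\varphi,\eta$ of $C$ with $\varphi-\mathrm{Id}=\partial\eta+\eta\partial$, and with the following properties:

- every simplex $\sigma$ of $\varphi(\hat z)$ has $\theta(\sigma)\le c-e^r$;
- the simplices of $\eta(\hat z)$ lie in a fixed slab, within distance $cr$ of a fixed point.

Since $\widehat M/A$ is a $\mathbb Z^n$-covering of $M$, the simplices of $\eta(\hat z)$ belong to at most $cr^n$ orbits of $A$. Let $\mathcal B\subset C_j\otimes_\Lambda k(\mathfrak p)$ be spanned by their boundaries, and put $z'=\varphi(z)$. Then $z'-z\in\mathcal B$, and $\nu=\dim\mathcal B\le cr^n$.

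*(ii) A determinant estimate.* Suppose that $z$ is not a boundary, so that $z\notin\mathcal B$. Choose simplices $\sigma_1,\dots,\sigma_\nu$ of $\eta(\hat z)$ whose boundaries form a basis of $\mathcal B$. In a $\Lambda$-basis of $C_j$ made of simplices, choose $\sigma'_0,\dots,\sigma'_\nu$ such that the corresponding minor
$$\Delta(z)=\det(\partial\sigma_1,\dots,\partial\sigma_\nu,z)$$
is non-zero. Then $\Delta(z)=\Delta(z')$ in the graded ring $\Lambda/\mathfrak p$.

The entries in the row of $\sigma'_l$ are rational combinations of elements $a\in A$ satisfying
$$\begin{aligned}|\theta(a)+\theta(\sigma_l')-\theta(\sigma_i)|&\le c&&\text{in the column }\partial\sigma_i,\\ \theta(a)+\theta(\sigma_l')&\ge-c&&\text{in the column }z,\\ \theta(a)+\theta(\sigma_l')&\le c-e^r&&\text{in the column }z'.\end{aligned}$$
Put $\delta=\sum_i\theta(\sigma_i)-\sum_l\theta(\sigma'_l)$. The homogeneous components of $\Delta(z)$ have degree at least $\delta-c(\nu+1)$. Those of $\Delta(z')$ have degree at most $\delta+c(\nu+1)-e^r$.

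Since these two elements are equal and non-zero, we get $e^r\le2c(\nu+1)$. This contradicts $\nu\le cr^n$ for large $r$. ∎

We can now prove the arithmetic restriction.

**Theorem 2.2.2.** *Let $G$ be solvable and let $\Gamma\subset G$ be realizable. Then there are $\gamma_1,\dots,\gamma_d\in\Gamma$, projecting to a basis of the vector space $G/[G,G]$, such that every eigenvalue of every $\operatorname{Ad}\gamma_i$ has algebraic modulus.*

*Proof.* *(i) Reduction.* The algebra $\mathfrak g'=[\mathfrak g,\mathfrak g]$ is nilpotent. The factors of its lower central series are quotients of tensor powers of $\mathfrak g'/\mathfrak g''$. So each eigenvalue of $\operatorname{Ad}\gamma$ is $1$ or a product of eigenvalues on $\mathfrak g'/\mathfrak g''$. Composing $\omega$ with $\mathfrak g\to\mathfrak g/\mathfrak g''$, we may suppose that $V=[G,G]$ is abelian.

Choose $\mathfrak p\in\mathcal P$, using Proposition 1.4.1 (a). Put $E=E(\mathfrak p)$, a finite dimensional rational subspace of $V$, and let $\Gamma_E\subset\Gamma$ be its stabilizer.

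*(ii) The eigenvalues of the elements of $\Gamma_E$ have algebraic moduli.* Let $\gamma\in\Gamma_E$ and let $\alpha$ be a weight of $V$. If $\operatorname{Re}\alpha=0$, then $|e^{\alpha(\gamma)}|=1$.

Otherwise, take $\zeta$ and $\theta$ as above. By Proposition 1.4.1 (b) and Lemma 2.2.1, the prime $\mathfrak p$ is not $\theta$-graded. By (1), we have $\zeta(E)\neq0$. Thus $\zeta(E)$ is a non-zero, finite dimensional rational subspace of $\mathbb C$, stable under multiplication by $e^{\alpha(\gamma)}$. This number is therefore algebraic, and so is its modulus.

*(iii) The image $Q_E$ of $\Gamma_E$ spans $G/V$.* Suppose that a non-zero linear form $\ell$ vanishes on $Q_E$. The morphisms $Q\to\mathbb R$ vanishing on $Q_E$ form a rational subspace of $\operatorname{Hom}(Q,\mathbb R)$. So we can approximate $\ell|_\Gamma$ by a morphism $\chi\colon\Gamma\to\mathbb Q$ vanishing on $A$ and on $\Gamma_E$.

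By (T), the group $N=\ker\chi$ satisfies the hypothesis of Proposition 1.4.1 (c). Since $\mathcal P$ is $\Gamma$-invariant, the orbit $\Gamma\cdot E$ splits into finitely many $N$-orbits. But these are indexed by $\Gamma/N\Gamma_E=\Gamma/N\cong\mathbb Z$, a contradiction. ∎

For $\lambda\in\mathbb R\setminus\{0\}$, let $\mathfrak g_\lambda$ be the Lie algebra defined by
$$[e_0,e_1]=e_1,\qquad[e_0,e_2]=\lambda e_2,\qquad[e_1,e_2]=0.$$
It determines $\lambda$ up to inversion. The first question is answered as follows.

**Theorem 2.2.3.** *Suppose that $\lambda$ is not a quotient $\log y/\log x$ with $x,y$ positive algebraic numbers. Then no closed manifold carries a Lie $\mathfrak g_\lambda$-foliation, and $\mathfrak g_\lambda$ is not the structural algebra of any riemannian foliation, regular or singular, on a closed manifold. This applies to all but countably many $\lambda$, and to every algebraic irrational $\lambda$.*

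*Proof.* Given such a Lie foliation, Theorem 2.2.2 provides $t\ne0$ such that $x=e^t$ and $y=e^{\lambda t}$ are algebraic. This contradicts the hypothesis. The statement on structural algebras follows from 1.2.

If $\lambda$ is algebraic and irrational, and $x\neq1$ is a positive algebraic number, then $x^\lambda$ is transcendental by the Gelfond–Schneider theorem (cf. [Ba]). ∎

**2.2.4. Remarks.**

(a) The conclusion extends to every Lie algebra having such a $\mathfrak g_\lambda$ as a quotient. For example, the unimodular algebra $\mathbb R^3\rtimes\mathbb R$ with weights $1$, $\sqrt2$, $-1-\sqrt2$ is excluded.

(b) Let $x,y\ne1$ be positive algebraic units. The mapping torus of a toral automorphism having them as eigenvalues carries a Lie $\mathfrak g_\lambda$-foliation, with $\lambda=\log y/\log x$. We do not decide the remaining countable set of values of $\lambda$.

**2.3. Second obstruction: roots of unity.** The ratios of $\Gamma(2,3)$ are rational, so Theorem 2.2.2 does not exclude this group. We need to locate the support more precisely. The splitting in step (ii) below is the one used by R. Bieri and R. Strebel [BS].

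**Theorem 2.3.1.** *The pseudogroup of isometries of the hyperbolic plane generated by $\Gamma(2,3)$ is compactly generated. It is not equivalent to the holonomy pseudogroup of any foliation of a closed manifold.*

*Proof.* By 1.3 and Lemma 1.3.1, it suffices to show that $\Gamma=\Gamma(2,3)$ is not realizable. Suppose that it is realized on $M$. Here $A=\mathbb Z[1/6]$.

Apply (T) to $\ell(b,a)=\log a$, with $\chi$ vanishing on $A$ and positive on the two generating dilations. Then
$$N=\ker\chi=A\rtimes\langle q\rangle,\qquad q=2^u/3^v,\quad u,v>0,$$
and $\widehat M/N\cong F\times\mathbb R$ with $F$ closed. For a character $\psi\colon A\to\mathbb C^*$, write $\mathfrak p_\psi$ for the kernel of the induced map $\Lambda\to\mathbb C$.

*(i) An upper bound for the support.* Lemma 2.2.1, applied to the zero ideal, shows that $H_*(C)$ is a torsion module. So $h\geq1$, and the ideal $I$ of Proposition 1.4.1 (c) is non-zero.

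Since $A$ is locally cyclic, $I$ contains a non-zero Laurent polynomial $\Pi$ in a single element $\varepsilon\in A\setminus\{0\}$. Therefore
$$\mathfrak p_\psi\text{ in the support}\ \Longrightarrow\ \Pi\big(\psi(q^j\varepsilon)\big)=0\ \text{ for some }j\in\mathbb Z.\tag{2}$$

*(ii) A point of the support.* We have $\widehat M/A\cong\overline F\times\mathbb R$, where $\overline F$ is an infinite cyclic covering of $F$. The holonomy gives an epimorphism $H_1(\overline F;\mathbb Z)\to A$. It transforms a suitable generator $S$ of the deck group into multiplication by $q$.

Triangulate $F$. Choose a finite connected subcomplex $K\subset\overline F$ which meets $SK$, whose translates cover $\overline F$, and which carries a loop of holonomy $a_0\ne0$. Put
$$F_+=\bigcup_{j\ge0}S^jK,\qquad F_-=\bigcup_{j\le0}S^jK,\qquad F_0=F_+\cap F_-.$$
The complex $F_0$ is finite, so the holonomy of its loops lies in $b\mathbb Z$ for some non-zero $b\in A$. Let $\psi(a)=\exp(2\pi i\,a/b)$.

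This character is trivial on the loops of $F_0$, so $H_0(F_0;\psi)\neq0$. The connected complex $F_\pm$ carries the holonomies $q^{\pm j}a_0$, $j\ge0$, whose denominators are unbounded. So $\psi$ is non-trivial on it, and $H_0(F_\pm;\psi)=0$.

The Mayer–Vietoris sequence gives $H_1(\overline F;\psi)\ne0$. If $C_{\mathfrak p_\psi}$ were acyclic, it would be contractible and this twisted homology would vanish. Hence $\mathfrak p_\psi$ is in the support.

*(iii) The contradiction.* The support is $\Gamma$-invariant. So it contains the prime of the character $a\mapsto\psi(6^{-k}a)$ for every $k\geq0$. By (2), for each $k$ there is $j$ such that
$$\exp\Big(2\pi i\,\frac{q^j\varepsilon}{6^kb}\Big)$$
is a root of $\Pi$.

If $j\ge0$, the 3-adic valuation of the fraction is at most $c-k$, with $c$ independent of $j$ and $k$. If $j\le0$, the same holds for its 2-adic valuation. So $\Pi$ vanishes at roots of unity of arbitrarily large order, which is impossible. ∎

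## 3. Appendix

We prove Proposition 1.4.1. Part (a) is a form of the acyclicity lemma of C. Peskine and L. Szpiro [PS]. The spaces $E(\mathfrak p)$ are analogous to the controllers of J. Roseblade [Ro]. Part (c) is in the spirit of the Thomason–Neeman finiteness theorem [Ne]. We give direct arguments.

The $\Lambda_i$ are Laurent polynomial rings over $\mathbb Q$, hence regular. For $j\ge i$, the ring $\Lambda_j$ is free over $\Lambda_i$. It is also smooth over $\Lambda_i$, because the characteristic is zero.

**3.1. Proof of (a).** Since $H_0(C)=\mathbb Q$, there is a largest $j$ with $H_j(C)\ne0$. The module $Z=C_j/\partial C_{j+1}$ has projective dimension at most $m$ over every $\Lambda_i$.

Take $0\ne z\in H_j(C)\subset Z$. Let $\mathfrak q$ be an associated prime of $\Lambda_iz$, of height $e$. The module $Z_{\mathfrak q}$ has a non-zero socle. By the Koszul resolution, this socle is $\operatorname{Tor}_e(k(\mathfrak q),Z_{\mathfrak q})$. So $e\le m$. As $i$ is arbitrary, we get $h\leq\operatorname{ht}\operatorname{Ann}(z)\le m$.

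Now let $J$ be the annihilator of a non-zero class with $\operatorname{ht}J=h$. For large $i$, the primes of $\Lambda_i$ of height $h$ containing $J\cap\Lambda_i$ form a finite non-empty set. By going-down, contraction makes these sets an inverse system. A point of its limit gives a prime of $\Lambda$ of height $h$ containing $J$. This prime belongs to $\mathcal P$. ∎

**3.2. Proof of (b).** Let $\mathfrak p\in\mathcal P$ and write $\mathfrak p_j=\mathfrak p\cap\Lambda_j$. Fix any $i$ with $\operatorname{ht}\mathfrak p_i=h$. For $j\ge i$, every prime containing $\mathfrak p_i\Lambda_j$ has height at least $h$. So $\mathfrak p_j$ is minimal over $\mathfrak p_i\Lambda_j$.

We first show that
$$E(\mathfrak p)=E(\mathfrak p_i)\subset A_i\otimes\mathbb Q.\tag{3}$$
Let $\theta\colon A\to\mathbb R$ be a morphism. If $\mathfrak p$ is $\theta$-graded, so is $\mathfrak p_i$.

Conversely, suppose that $\mathfrak p_i$ is $\theta$-graded. The ideal $\mathfrak p^*$ generated by the homogeneous elements of $\mathfrak p$ is prime, because the grading group is totally ordered. It contains $\mathfrak p_i$. By minimality, $\mathfrak p^*\cap\Lambda_j=\mathfrak p_j$ for all $j\ge i$, so $\mathfrak p=\mathfrak p^*$ is graded. Now (1) gives (3).

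Next, choose $f_1,\dots,f_h\in\mathfrak p_i$ forming a regular system of parameters of $(\Lambda_i)_{\mathfrak p_i}$. By smoothness, $\mathfrak p_i\Lambda_j$ is a radical ideal. So the $f_l$ generate the maximal ideal of each $(\Lambda_j)_{\mathfrak p_j}$, and hence that of $\Lambda_{\mathfrak p}$. By flatness, their Koszul complex resolves $k(\mathfrak p)$ over $\Lambda_{\mathfrak p}$.

For any homology class $z$ and large $j$, the ideal $\operatorname{Ann}(z)\cap\Lambda_j$ has height at least $h$. In the $h$-dimensional local ring $(\Lambda_j)_{\mathfrak p_j}$, it therefore generates an ideal containing a power of the maximal ideal. Hence each $f_l$ is locally nilpotent on $H_*(C_{\mathfrak p})\neq0$.

A locally nilpotent endomorphism of a non-zero module is not injective. So the cone of $f_1$ on $C_{\mathfrak p}$ has non-zero homology, on which the other $f_l$ are again locally nilpotent. After $h$ steps we find that $C\otimes_\Lambda k(\mathfrak p)$ is not acyclic. ∎

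**3.3. Proof of (c).** Let $\mathcal I$ be the set of finitely generated ideals of height at least $h$. It is countable and stable under products. So there is a sequence $I_1\supset I_2\supset\cdots$ in $\mathcal I$ such that every member of $\mathcal I$ contains some $I_s$. By the definition of $h$, every finitely generated submodule of $H_*(C)$ is annihilated by a member of $\mathcal I$.

Suppose that, for every $s$, the support has a prime $\mathfrak q_s$ containing no $N$-conjugate of $I_s$. Consider the right $\mathbb Q[N]$-modules
$$U_s=\Lambda_{\mathfrak q_s}\otimes_\Lambda\mathbb Q[N],\qquad U=\prod_sU_s\Big/\bigoplus_sU_s.$$
We compute the homology of $U\otimes_{\mathbb Q[N]}C$ in two ways.

*(i) It is non-zero.* Over $\mathbb Q[N]$, the complex $C$ is homotopy equivalent to a finite complex of finitely generated free modules. Hence
$$H_*(U\otimes_{\mathbb Q[N]}C)=\prod_sH_*(C_{\mathfrak q_s})\Big/\bigoplus_sH_*(C_{\mathfrak q_s})\neq0.$$

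*(ii) It is zero.* Let $I\in\mathcal I$, and let $\mathcal K$ be the Koszul complex of a finite set of generators of $I$. As a $\Lambda$-module, $U_s$ is a direct sum of localizations of $\Lambda$ at $N$-conjugates of $\mathfrak q_s$. For large $s$, none of these primes contains $I$, so $U_s\otimes_\Lambda\mathcal K$ is acyclic. As $\mathcal K$ is finite and free, $U\otimes_\Lambda\mathcal K$ is acyclic too.

A module $H$ annihilated by $I$ is a direct summand of $\mathcal K\otimes_\Lambda H$, whose differential vanishes. So $\operatorname{Tor}^\Lambda_*(U,H)=0$. Passing to direct limits, we get $\operatorname{Tor}^\Lambda_*(U,H_*(C))=0$. Therefore $U\otimes_\Lambda C$ is acyclic.

The group $N/A$ acts on this complex by $\gamma(u\otimes z)=u\gamma^{-1}\otimes\gamma z$. Since $C$ is free over $\mathbb Q[N]$, we obtain a bounded acyclic complex of free $\mathbb Q[N/A]$-modules. Its complex of coinvariants, which is $U\otimes_{\mathbb Q[N]}C$, is then acyclic.

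This contradiction shows that some $I=I_s$ has the required property.

Finally, fix $i$ with $\operatorname{ht}(I\cap\Lambda_i)\ge h$. Every element of $\mathcal P$ has an $N$-conjugate $\mathfrak p$ containing $I$. Then $\mathfrak p\cap\Lambda_i$ has height exactly $h$, and it is one of the finitely many minimal primes of $I\cap\Lambda_i$. By (3), it determines $E(\mathfrak p)$. ∎
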